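\documentclass[12pt]{article}
\usepackage[margin=0.75in]{geometry}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{lmodern}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bU}{\boldsymbol{U}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\bAA}{\mathbb{A}}
\newcommand{\bDD}{\mathbb{D}}
\newcommand{\bFF}{\mathbb{F}}
\newcommand{\bGG}{\mathbb{G}}
\newcommand{\bHH}{\mathbb{H}}
\newcommand{\bII}{\mathbb{I}}
\newcommand{\bSS}{\mathbb{S}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\Dt}{\mathrm{D}_t}
\newcommand{\one}{\mathbf{1}}

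\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\title{Global weak solutions to the three-dimensional Navier--Stokes--Fourier system for a perfect gas with nonlinear density-dependent viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study spatially periodic three-dimensional flows of a viscous heat-conducting perfect gas, whose viscosities depend on the density, vanish in vacuum and obey the Bresch--Desjardins relation. The pressure is $R\rho\theta$, with no cold or radiative component. We prove that global-in-time weak solutions exist for large initial data, which may contain vacuum. The theorem covers every shear viscosity $\rho^\alpha$ with $2/3<\alpha<2$, together with heat conductivities comparable to $(1+\rho^\alpha)(1+\theta)^a$, where $a>\max\{\alpha/(6\alpha-4),\alpha-1\}$. For $1<\alpha<3/2$ this allows the square-root growth in the temperature predicted for hard spheres. The solutions satisfy the energy and entropy inequalities, and the temperature satisfies a renormalized variational inequality in which Fourier's law holds also on the vacuum set.
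\end{abstract}

\section{Introduction}\label{sec:1}

The mathematical theory of the viscous heat-conducting perfect gas goes back to the local existence theorem of Nash \cite{Nash}. Global solutions were found by Kazhikhov and Shelukhin \cite{KS} in one space dimension and by Matsumura and Nishida \cite{MN} near equilibrium; for recent large-data results in two dimensions see Lei and Song \cite{LS} and the references given there. In three dimensions, the established large-data theories modify the equation of state. Those of Feireisl \cite{F} and of Feireisl and Novotn\'y \cite{FN}, which extend the barotropic theory of Lions \cite{Lions}, need a pressure that grows superlinearly with the density. Bresch and Desjardins \cite{BD} proved stability of weak solutions for a special class of density-dependent viscosities. They add to $R\rho\theta$ a \textit{cold pressure} that is singular in vacuum, and take the heat conductivity comparable to $(1+\rho)(1+\theta^a)$ with $a\geq2$. A cold pressure is also used in the construction of Mucha, Pokorn\'y and Zatorska \cite{MPZ}.

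For barotropic flows the cold pressure is no longer needed. After the stability theorem of Mellet and Vasseur \cite{MV}, existence was proved by Vasseur and Yu \cite{VY} and by Li and Xin \cite{LX} for the shear viscosity $\mu(\rho)=\rho$. Nonlinear laws $\mu(\rho)$ with the physical stress tensor were treated by Bresch, Vasseur and Yu \cite{BVY}. For heat-conducting flows the work closest to ours is the preprint of Guo and Xie \cite{GX}, which also addresses the removal of the cold pressure. We do not use its results, and we do not claim to be the first to consider the law $p=R\rho\theta$ in this setting. To the best of our knowledge, however, existence for the perfect gas has remained open for nonlinear laws $\mu(\rho)$. It has likewise remained open, even for $\mu(\rho)=\rho$, for the exponents $1/2\le a\le1$ that kinetic theory suggests for the conductivity of a gas.

This paper proves existence for a general class of nonlinear viscosities and for all $a$ above an explicit threshold; see Theorem \ref{thm:1}. The threshold is $1/2$ for $\mu(\rho)=\rho$, and it drops to $1/3$ for $\mu(\rho)=\rho^{4/3}$.

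Our starting point is the approach of Bul\'{\i}\v{c}ek, M\'alek and S\"uli \cite{BMS} to nonisothermal incompressible polymeric fluids. Unable to integrate either the energy flux or the entropy flux, they work with a variational inequality for truncations of the temperature and a global energy inequality. Estimates are then needed only on sublevel sets of the temperature, and weak limits are identified away from the set where the model degenerates. (Renormalized temperature inequalities also appear in \cite{F}.) In our problem the degenerate set is the vacuum, and three further arguments are required. The first is an interpolation inequality that closes the estimates for slowly growing conductivities. The second recovers the total energy, which the Galerkin scheme does not conserve. The third defines the temperature on the vacuum set so that a single function satisfies the renormalized inequality for all concave truncations. Other tools are credited where they are used, and a plan of the paper closes Section \ref{sec:2}.

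\section{Formulation of the model}\label{sec:2}

Let $\Omega:=\mathbb{R}^3/\mathbb{Z}^3$, $T>0$, $Q_t:=(0,t)\times\Omega$ and $Q:=Q_T$. We omit the Lebesgue measure from integrals and write $\|\cdot\|_s$ for the norm of $L^s(\Omega)$. The unknowns are the density $\rho\geq0$, the velocity $\bu$ and the absolute temperature $\theta>0$. With the specific heat scaled to $1$, the specific internal energy is $\theta$. The pressure and the specific entropy are
\[
p:=R\rho\theta,\qquad \eta:=\log\theta-R\log\rho,
\]
where $R>0$ is arbitrary. We put $(\nabla\bu)_{ij}:=\partial_ju_i$ and $\Dt:=\partial_t+\bu\cdot\nabla$, and denote by $\bDD(\bu)$ and $\bAA(\bu)$ the symmetric and antisymmetric parts of $\nabla\bu$. The viscous stress is
\[
\bSS[\bu]:=2\mu(\rho)\bDD(\bu)+\lambda(\rho)(\dv\bu)\bII,\qquad \lambda(\rho):=2(\rho\mu'(\rho)-\mu(\rho)).
\]
The second formula is the Bresch--Desjardins relation.

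\medskip\noindent\textbf{Statement of the initial-value problem.} We consider in $Q$ the system
\begin{align}
\partial_t\rho+\dv(\rho\bu)&=0,\label{eq:mass}\\
\partial_t(\rho\bu)+\dv(\rho\bu\otimes\bu)+\nabla p&=\dv\bSS[\bu],\label{eq:mom}\\
\partial_t(\rho\theta)+\dv(\rho\theta\bu)-\dv(\kappa(\rho,\theta)\nabla\theta)&=\bSS[\bu]:\nabla\bu-p\dv\bu,\label{eq:temp}
\end{align}
with $(\rho,\rho\bu,\rho\theta)=(\rho_0,\rho_0\bu_0,\rho_0\theta_0)$ at $t=0$. Two functions of the density will occur throughout:
\[
\sigma(\rho):=\int_0^\rho\frac{\mu'(s)}{\sqrt s}\dd s,\qquad \omega(\rho):=\frac{\rho}{\mu'(\rho)}.
\]
The data are assumed to satisfy
\begin{align}\label{eq:data}
\rho_0\geq0,\quad \rho_0\not\equiv0,\quad \sigma(\rho_0)\in W^{1,2}(\Omega),\quad \theta_0>0,\quad \rho_0\big(|\bu_0|^2+\theta_0+|\log\theta_0|\big)\in L^1(\Omega).
\end{align}
The total energy is $E(t):=\int_\Omega(\frac12\rho|\bu|^2+\rho\theta)(t)$, and $E_0$ is the energy of the data.

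\medskip\noindent\textbf{Assumptions on the material functions.} The letters $c$ and $C$ stand for positive constants. We suppose that $\mu\in C^\infty((0,\infty))$ is positive and that
\begin{gather}
\alpha_1\mu(\rho)\leq\rho\mu'(\rho)\leq\alpha_2\mu(\rho)\quad\mbox{for all $\rho>0$},\qquad \tfrac23<\alpha_1\leq\alpha_2<\infty,\label{eq:mu1}\\
\mu(\rho)\geq c\rho^{\alpha_0}\ \mbox{ for $\rho\leq1$},\qquad \mu(\rho)\geq c\rho^{\alpha_\infty}\ \mbox{ for $\rho\geq1$},\qquad \tfrac23<\alpha_\infty\leq\tfrac43\leq\alpha_0<2.\label{eq:mu2}
\end{gather}
The conductivity $\kappa\in C([0,\infty)^2)\cap C^\infty((0,\infty)^2)$ is required to satisfy
\begin{align}\label{eq:kappa}
c\leq\frac{\kappa(\rho,\theta)}{(1+m(\rho))(1+\theta)^a}\leq C,\qquad a>a_*:=\max\Big\{\alpha_0-1,\ \frac{\alpha_\infty}{6\alpha_\infty-4}\Big\},
\end{align}
where
\begin{align}\label{eq:cases}
\mbox{either\quad (A)\ \ $m=\mu$,\qquad or\quad (B)\ \ $m(\rho)=\rho$,\ \ $\alpha_\infty=1$\ \ and\ \ $a\geq2$.}
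\end{align}
For $\mu(\rho)=\rho^\alpha$ with $2/3<\alpha<2$ we take $\alpha_\infty=\min\{\alpha,4/3\}$ and $\alpha_0=\max\{\alpha,4/3\}$. Case (A) then gives the range stated in the abstract. Case (B) accommodates the conductivity of \cite{BD}, together with viscosities such as $\rho^{n_1}+\rho^{n_2}$, $2/3<n_1<1<n_2$.

By \eqref{eq:mu1} the function $\mu(\rho)\rho^{-\alpha_1}$ is nondecreasing and $\frac23\mu+\lambda\geq2(\alpha_1-\frac23)\mu$. Hence $\mu$, $\sigma$ and $\omega$ extend continuously by $0$ to $\rho=0$, and
\begin{gather}
c\mu|\bDD(\bu)|^2\leq\bSS[\bu]:\nabla\bu,\qquad |\bSS[\bu]|\leq C\mu|\bDD(\bu)|,\qquad c\rho^2\leq\omega\mu\leq C\rho^2,\label{eq:el1}\\
\omega\leq C\rho^{2-\alpha_0}\ \mbox{ for $\rho\leq1$},\qquad \omega\leq C(1+\rho)^{2-\alpha_\infty},\qquad \mu/\sqrt\rho\leq\sigma\leq C\mu/\sqrt\rho.\label{eq:el2}
\end{gather}
For $\rho\geq1$ we have $\sigma^6\geq c\rho^{6\alpha_1-3}$ and $\sigma^6\geq c\mu^{6-3/\alpha_1}$. Both exponents exceed $1$, so
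\begin{align}\label{eq:el3}
(\rho+\mu)^{q_0}\leq C(1+\sigma^6)\quad\mbox{for some $q_0>1$}.
\end{align}

For a smooth positive solution of \eqref{eq:mass} let $\bz:=\nabla\mu(\rho)/\rho$. Then $\sqrt\rho\,\bz=\nabla\sigma(\rho)$ and $\nabla\rho=\omega\bz$. The matrix $\nabla\bz$ is symmetric, since $\bz$ is a gradient. Taking the gradient of $\partial_t\mu+\dv(\mu\bu)+\frac12\lambda\dv\bu=0$ gives the identity on which \cite{BD} rests:
\begin{align}\label{eq:z}
\partial_t(\rho\bz)+\dv(\rho\bz\otimes\bu)=\dv\big(\mu\bAA(\bu)-\tfrac12\bSS[\bu]\big).
\end{align}

In Section \ref{sec:3} we construct smooth approximate solutions and estimate them for as long as their internal energy stays below a fixed level. The estimates do not control the energy flux $\rho|\bu|^2\bu$, which is why the heat balance will be imposed in renormalized form. Section \ref{sec:4} contains the definition of a weak solution, the existence theorem and its proof.

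\section{Approximate solutions and a priori estimates}\label{sec:3}

There are two parameters: $r\in(0,1)$, which runs through a sequence tending to $0$, and an integer $N$. We discretize the effective velocity $\bw=\bu+\bz$, following Bresch, Desjardins and Zatorska \cite{BDZ}. As in \cite{BVY}, we add a cubic drag and the generalized Bohm force of \cite{BCNV}.

\bigskip\noindent\textbf{Step 0.} We first regularize the data. Choose smooth $\bu_0^r$ and $\theta_0^r>0$ such that
\[
\int_\Omega\rho_0\big(|\bu_0^r-\bu_0|^2+|\theta_0^r-\theta_0|+|\log\theta_0^r-\log\theta_0|\big)\leq r.
\]
Define $\rho_0^r>0$ by mollifying $\sigma(\rho_0)$, adding a small positive constant and applying $\sigma^{-1}$. By \eqref{eq:el3} we can arrange that $\int_\Omega|\rho_0^r-\rho_0|(1+|\bu_0^r|^2+\theta_0^r+|\log\theta_0^r|)\leq r$. Along a subsequence, $\rho_0^r\to\rho_0$ a.e., and $(\bu_0^r,\theta_0^r)\to(\bu_0,\theta_0)$ a.e.~on $\{\rho_0>0\}$. The norms in \eqref{eq:data} remain bounded, and
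\[
E_0^r:=\int_\Omega\Big(\tfrac12\rho_0^r|\bu_0^r|^2+\rho_0^r\theta_0^r+r|\nabla\sigma(\rho_0^r)|^2\Big)\to E_0.
\]
We take $r$ so small that $E_0^r\leq E_0+1$ and $\int_\Omega\rho_0^r\geq\frac12\int_\Omega\rho_0$.

Let $X_N$ be the space of $\mathbb{R}^3$-valued trigonometric polynomials of degree at most $N$. We seek $\bw(t)\in X_N$ and positive functions $\rho$, $\theta$ such that, with $\bu:=\bw-\bz$,
\begin{gather}
\partial_t\rho+\dv(\rho\bw)=\Delta\mu(\rho),\label{eq:G1}\\
\ddt\int_\Omega\rho\bu\cdot\bphi=\int_\Omega\big(\rho\bu\otimes\bu+p\bII-\bSS[\bu]-r\bSS[\bz]\big):\nabla\bphi-r\int_\Omega\omega|\bu|^2\bu\cdot\bphi\quad\forall\,\bphi\in X_N,\label{eq:G2}\\
\rho\Dt\theta-\dv(\kappa\nabla\theta)=\Phi-p\dv\bu.\label{eq:G3}
\end{gather}
Equation \eqref{eq:G1} is just \eqref{eq:mass}, so \eqref{eq:z} holds. The initial values are $\rho_0^r$, $\theta_0^r$ and, for $\bw$, the $L^2$-projection of $\bu_0^r+\nabla\mu(\rho_0^r)/\rho_0^r$ onto $X_N$. We always take $N$ so large that $|\bu(0)-\bu_0^r|\leq r$. The heating term is
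\[
\Phi:=|J_r\bHH|^2,\qquad \bHH:=\frac{\rho}{\rho+r}\,\bGG,\qquad \bGG:=\sqrt{2\mu}\,\big(\bDD(\bu)-\tfrac13(\dv\bu)\bII\big)+\tfrac13\sqrt{2\mu+3\lambda}\,(\dv\bu)\bII.
\]
Here $\bHH$ is extended by zero to $t<0$, and $J_r$ is convolution in time and space with a smooth probability density supported in $\{0<t<r,\ |x|<r\}$. Thus $\Phi(t)$ depends only on the past. Since $|\bGG|^2=\bSS[\bu]:\nabla\bu$,
\begin{align}\label{eq:Phi}
\int_{Q_t}\Phi\leq\int_{Q_t}\bSS[\bu]:\nabla\bu,\qquad \sup_{Q_t}\Phi\leq C(r)\int_{Q_t}\bSS[\bu]:\nabla\bu.
\end{align}

\bigskip\noindent\textbf{Step 1.} We solve the approximate problem locally in time. By \eqref{eq:z}, equation \eqref{eq:G2} is equivalent to
\begin{align}\label{eq:G4}
\int_\Omega\rho\Dt\bw\cdot\bphi=\int_\Omega\big(p\bII-\tfrac12\bSS[\bu]-\mu\bAA(\bu)-r\bSS[\bz]\big):\nabla\bphi-r\int_\Omega\omega|\bu|^2\bu\cdot\bphi\quad\forall\,\bphi\in X_N.
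\end{align}
Let $\bw$ be a given $X_N$-valued function that is $\frac12$-H\"older continuous in time. In this step constants may depend on $r$, $N$, $T$ and $\sup|\bw|$.

The maximum principle for \eqref{eq:G1} confines $\rho$ to a compact subset of $(0,\infty)$. The equation is therefore uniformly parabolic and has a unique classical solution, with a H\"older bound \cite[Chapter V]{LSU}. The function $M:=\mu(\rho)$ satisfies
\[
\partial_tM-\mu'(\rho)\Delta M+\bw\cdot\nabla M=-\rho\mu'(\rho)\dv\bw.
\]
The $L^s$ estimates of \cite[Chapter IV]{LSU}, applied to this equation and successively to its spatial derivatives, bound all spatial derivatives of $\rho$, and hence of $\bu$. The maximum principle then confines the solution of \eqref{eq:G3} to a compact subset of $(0,\infty)$. So \eqref{eq:G3} also has a unique classical solution.

Insert these functions in \eqref{eq:G4} and replace $\partial_t\bw$ by $\partial_t\widehat{\bw}$. This determines $\partial_t\widehat{\bw}(t)\in X_N$, with $|\partial_t\widehat{\bw}|\leq C$. Suppose that a solution is known on $[0,t_0]$, where $t_0\geq0$. Its extensions $\bw$ to $[t_0,t_0+t_*]$ with $\frac12$-H\"older constant at most $1$ form a compact convex subset of $C([t_0,t_0+t_*];X_N)$. For small $t_*$ the map $\bw\mapsto\widehat{\bw}$, with $\widehat{\bw}(t_0)=\bw(t_0)$, preserves this set. It is continuous, by the estimates and uniqueness just mentioned. Schauder's theorem thus prolongs the solution by a time $t_*$ that depends only on $r$, $N$, $T$ and a bound for $\bw$ on $[0,t_0]$.

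\bigskip
In Steps 2--6 we consider a solution on an interval $[0,\tau]\subset[0,T]$ on which
\begin{align}\label{eq:stop}
\Theta(t):=\int_\Omega\rho\theta(t)\leq L:=E_0+2.
\end{align}
Unless indicated otherwise, constants are now independent of $r$, $N$ and $\tau$.

\bigskip\noindent\textbf{Step 2.} We begin with the entropy. Equations \eqref{eq:mass} and \eqref{eq:G3} give
\[
\ddt\int_\Omega\rho\eta=\int_\Omega\Big(\frac\Phi\theta+\kappa|\nabla\log\theta|^2\Big).
\]
As $\log\theta\leq\theta$ and $\rho\log\rho\geq-1$, it follows from \eqref{eq:stop} that
\begin{align}\label{eq:ent}
\sup_{[0,\tau]}\int_\Omega\rho\big(|\log\rho|+|\log\theta|\big)+\int_{Q_\tau}\kappa|\nabla\log\theta|^2\leq C.
\end{align}
Mass is conserved. By Chebyshev's inequality for the measure $\rho\dd x$, the set
\[
\Omega_t:=\{x:\ |\log\rho(t,x)|+|\log\theta(t,x)|\leq C_1\}
\]
carries at least half of the mass if $C_1$ is large. Since $\rho\leq\mathrm{e}^{C_1}$ there, we have $|\Omega_t|\geq c$. The Sobolev--Poincar\'e inequality therefore yields
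\begin{align}\label{eq:poin}
\|f\|_6\leq C\big(\|\nabla f\|_2+\|f\|_{L^\infty(\Omega_t)}\big)\qquad\forall\,f\in W^{1,2}(\Omega).
\end{align}

\bigskip\noindent\textbf{Step 3.} Fix $\delta$ with $0<\delta<\min\{1,a-a_*\}$ and put $A:=1+a-\delta$. We introduce the following functions of time:
\begin{gather*}
X:=\int_\Omega\kappa|\nabla\theta|^2\big(\theta^{-2}+(1+\theta)^{-1-\delta}\big),\qquad B:=\int_\Omega\theta\omega|\bz|^2=\int_\Omega\frac{\theta|\nabla\rho|^2}{\omega},\\
D:=\int_\Omega\mu|\nabla\bu|^2,\qquad Y:=\int_\Omega\omega\theta^2,\qquad Z:=1+X+B.
\end{gather*}
By \eqref{eq:el1}, $\int_\Omega p|\dv\bu|\leq C\sqrt{YD}$. We multiply \eqref{eq:G3} by $(1+\theta)^{-\delta}$, in the manner of Boccardo and Gallou\"et \cite{BG}. Using $\Phi\geq0$, \eqref{eq:stop} and \eqref{eq:ent}, we find
\begin{align}\label{eq:X}
\int_0^\tau X\leq C+C\int_0^\tau\sqrt{YD}.
\end{align}
Moreover, \eqref{eq:kappa} and $\delta<a$ imply that
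\begin{align}\label{eq:X2}
\int_\Omega(1+m(\rho))\frac{|\nabla\theta|^2}{\theta}+\int_\Omega\big|\nabla(1+\theta)^{A/2}\big|^2\leq CX.
\end{align}

\bigskip\noindent\textbf{Step 4.} We show that $Y$ grows sublinearly with $Z$; this is where $a>a_*$ is needed. Write $\alpha:=\alpha_\infty$. We have $(1+\rho)^{\alpha-2}\leq C/\omega$ by \eqref{eq:el2}, and $(1+\rho)^\alpha\leq C(1+m(\rho))$ in both cases of \eqref{eq:cases}. Apply \eqref{eq:poin} to $(1+\rho)^{\alpha/2}\theta^{1/2}$ and to $(1+\theta)^{A/2}$. In view of \eqref{eq:X2}, this gives
\begin{align}\label{eq:L3}
\|(1+\rho)^\alpha\theta\|_3+\|(1+\theta)^A\|_3\leq CZ.
\end{align}
We claim that, for some $q>1$,
\begin{align}\label{eq:key}
\int_\Omega(\omega\theta^2)^q+\int_\Omega\omega\theta\leq CZ,\qquad\mbox{and hence}\qquad Y\leq CZ^{1/q}.
\end{align}

Consider first the set $\{\rho\leq1\}$, and let $s:=2-\alpha_0\in(0,\frac23]$. There $(\omega\theta^2)^q\leq C(\rho\theta)^s\theta^{2q-s}$. Since $1/(1-s)\leq3$, H\"older's inequality bounds the integral over this set by $CL^s\|\theta^{2q-s}\|_3$. As $2-s=\alpha_0<A$, this is at most $CZ$ for $q$ close to $1$.

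On the set $\{\rho>1\}$ we write
\[
(\omega\theta^2)^q\leq C\rho^{(2-\alpha)q}\theta^{2q}=C(\rho\theta)^{2/3}(\rho^\alpha\theta)^{s_q}(\theta^{A_q})^{1-s_q},
\]
where
\[
s_q:=\frac{(2-\alpha)q-\frac23}{\alpha},\qquad A_q:=\frac{2q-\frac23-s_q}{1-s_q}.
\]
For $q=1$ we have $s_1\in[0,1)$ and $A_1=1+\alpha/(6\alpha-4)<A$. So $s_q\in(0,1)$ and $A_q<A$ for $q>1$ close to $1$. By H\"older's inequality and \eqref{eq:L3}, the integral over this set is at most
\[
CL^{2/3}\|\rho^\alpha\theta\|_3^{s_q}\|\theta^{A_q}\|_3^{1-s_q}\leq CZ.
\]
Finally, $\alpha>\frac23$ gives $\omega\theta\leq C(1+\rho)^{2/3}(1+\rho)^\alpha\theta$. The integral of this is at most $CZ$ by \eqref{eq:L3} and conservation of mass. This proves \eqref{eq:key}.

\bigskip\noindent\textbf{Step 5.} We now close the estimates. Testing \eqref{eq:z} with $\bz$ gives
\[
\ddt\int_\Omega\rho|\bz|^2=\int_\Omega\bSS[\bu]:\nabla\bz=\int_\Omega\bSS[\bz]:\nabla\bu.
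\]
Take $\bphi=\bw=\bu+\bz$ in \eqref{eq:G4} and set $\mathcal K:=\int_\Omega\rho\big(\frac12|\bw|^2+(\frac12+r)|\bz|^2\big)$. Then
\begin{align}\label{eq:BD}
\begin{aligned}
&\ddt\mathcal K+\int_\Omega\Big(\tfrac12\bSS[\bu]:\nabla\bu+\mu|\bAA(\bu)|^2+r\bSS[\bz]:\nabla\bz+r\omega|\bu|^4\Big)+RB\\
&\qquad=\int_\Omega p\dv\bu-R\int_\Omega\rho\nabla\theta\cdot\bz+r\int_\Omega\rho\dv(|\bu|^2\bu).
\end{aligned}
\end{align}
In the last term we used $\omega\bz=\nabla\rho$ and integrated by parts. By \eqref{eq:el1} that term is at most $\frac r2\int_\Omega\omega|\bu|^4+CrD$. It is absorbed on the left-hand side if $r$ is small, which we assume from now on.

In case (A) we estimate the middle term by means of
\[
\rho|\nabla\theta||\bz|\leq\tfrac12\theta\omega|\bz|^2+C\mu|\nabla\theta|^2/\theta
\]
and \eqref{eq:X2}. In case (B) we use $\rho|\nabla\theta||\bz|\leq\rho|\bz|^2+C\kappa|\nabla\log\theta|^2$. With $D_r:=r\int_\Omega(\mu|\nabla\bz|^2+\omega|\bu|^4)$, both cases lead to
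\[
\ddt\mathcal K+c(D+B+D_r)\leq C(\mathcal K+X+Y).
\]
Gronwall's lemma, followed by \eqref{eq:X}, Young's inequality and \eqref{eq:key}, gives
\[
\sup_{[0,\tau]}\mathcal K+\int_0^\tau(D+D_r+Z)\leq C+C\int_0^\tau Y\leq C+C\int_0^\tau Z^{1/q}.
\]
Since $q>1$, the left-hand side is bounded. Applying \eqref{eq:poin} to $\sigma(\rho)$ and recalling \eqref{eq:el3}, we arrive at
\begin{gather}
\sup_{[0,\tau]}\Big(\|\sigma(\rho)\|_{W^{1,2}(\Omega)}+\|\rho+\mu\|_{q_0}+\int_\Omega\rho\big(|\bu|^2+\theta+|\log\theta|\big)\Big)\leq C,\label{eq:B1}\\
\int_{Q_\tau}\Big(\mu|\nabla\bu|^2+\kappa|\nabla\log\theta|^2+\frac{\theta|\nabla\rho|^2}{\omega}+(\omega\theta^2)^q+\omega\theta+\theta+\Phi\Big)\leq C.\label{eq:B2}
\end{gather}

\bigskip\noindent\textbf{Step 6.} The artificial terms give additional bounds. By \eqref{eq:el1},
\[
\int_\Omega\omega|\bz|^4=-\int_\Omega\rho\dv(|\bz|^2\bz)\leq C\Big(\int_\Omega\omega|\bz|^4\Big)^{1/2}\Big(\int_\Omega\mu|\nabla\bz|^2\Big)^{1/2},
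\]
so $r\int_\Omega\omega|\bz|^4\leq CD_r$. Let $b:=(3\alpha_1-2)/4>0$, $f:=\max\{\rho,1\}^b$ and $H:=\max_\Omega f$. Then $|\nabla f|^4\leq C\omega|\bz|^4$. By Morrey's inequality, $f\geq H/2$ on a ball of radius $\ell=\min\{\frac12,cH^4\|\nabla f\|_4^{-4}\}$. Conservation of mass gives $\ell^3H^{1/b}\leq C$, and therefore
\[
\|\rho\|_\infty^{1/3+4b}\leq C(1+\|\nabla f\|_4^4).
\]
Since $\omega^{1+3b}\leq C(1+\rho\|\rho\|_\infty^{1/3+4b})$ by \eqref{eq:el2}, we conclude that
\begin{align}\label{eq:B3}
r\int_{Q_\tau}\Big(\mu|\nabla\bz|^2+\omega|\bu|^4+\omega|\bz|^4+\omega^{1+3b}\Big)\leq C.
\end{align}
H\"older's inequality then shows that
\begin{align}\label{eq:B4}
r\int_{Q_\tau}\big(|\bSS[\bz]|+\omega|\bu|^3\big)\leq Cr^\gamma,\qquad \gamma:=\frac{3b}{4(1+3b)}.
\end{align}

\bigskip\noindent\textbf{Step 7.} We continue the solution. While \eqref{eq:stop} holds, $\int_{\Omega_t}|\bw|^2\leq C$ and $|\Omega_t|\geq c$. A nonzero element of $X_N$ vanishes only on a null set, and the unit sphere of $X_N$ is compact. Hence $\sup|\bw|\leq C(N)$. Finitely many applications of Step 1 now produce a solution satisfying \eqref{eq:stop} on an interval $[0,\tau_N]$, where
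\begin{align}\label{eq:alt}
\mbox{either}\quad\tau_N=T\quad\mbox{or}\quad\Theta(\tau_N)=L.
\end{align}
Integration of \eqref{eq:G3} gives
\begin{align}\label{eq:Theta}
\Theta(t)=\Theta(0)+\int_{Q_t}(\Phi-p\dv\bu).
\end{align}
By \eqref{eq:Phi} and \eqref{eq:B2}, the integrand is bounded by $C(r)$ in $L^{2q/(q+1)}(Q_{\tau_N})$. For fixed $r$, the functions $\Theta$ therefore have a modulus of continuity that is independent of $N$.

\section{Existence of weak solutions}\label{sec:4}

The velocity has no meaning in vacuum, and we set $\bu=\boldsymbol0$ there. As in \cite{BVY}, the symbol $\nabla\bu$ denotes the matrix field, equal to zero in vacuum, that is determined by the distributional identity
\begin{align}\label{eq:grad}
\nabla(\mu(\rho)\bu)=\mu(\rho)\nabla\bu+\sqrt\rho\,\bu\otimes\nabla\sigma(\rho).
\end{align}
The quantities $\dv\bu$ and $\bSS[\bu]$ are computed from this field. We also write $\nabla\theta:=\theta\nabla\log\theta$.

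\begin{definition}[Weak solution]\label{def:1}
A triple $(\rho,\bu,\theta)$, with $\rho\geq0$ and $0<\theta<\infty$ a.e.~in $Q$, is a weak solution of \eqref{eq:mass}--\eqref{eq:temp} if the following conditions hold.
\begin{itemize}
\item We have $\sigma(\rho)\in L^\infty(0,T;W^{1,2}(\Omega))$, $\log\theta\in L^2(0,T;W^{1,2}(\Omega))$, the identity \eqref{eq:grad}, and
\[
\rho(|\bu|^2+\theta+|\log\theta|)\in L^\infty(0,T;L^1(\Omega)),\qquad \mu|\nabla\bu|^2+\kappa|\nabla\log\theta|^2+\omega\theta^2\in L^1(Q).
\]
\item For all $\psi\in C^1_c([0,T)\times\Omega)$ and all $\chi\in C^1([0,\infty))$ with $\chi'\in C_c((0,\infty))$, in particular for $\chi=1$,
\begin{align}\label{eq:w1}
\int_Q\rho\chi(\rho)\Dt\psi+\int_\Omega\rho_0\chi(\rho_0)\psi(0)=\int_Q\rho^2\chi'(\rho)(\dv\bu)\psi.
\end{align}
\item For all $\bpsi\in C^1_c([0,T)\times\Omega;\mathbb{R}^3)$,
\begin{align}\label{eq:w2}
\int_Q\rho\bu\cdot\Dt\bpsi-\int_Q(\bSS[\bu]-p\bII):\nabla\bpsi+\int_\Omega\rho_0\bu_0\cdot\bpsi(0)=0.
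\end{align}
\item For all nonnegative $\psi\in C^1_c([0,T)\times\Omega)$ and all concave nondecreasing $h\in C^2([0,\infty))$ that are constant for large arguments,
\begin{align}\label{eq:w3}
\begin{aligned}
&-\int_Q\rho h(\theta)\Dt\psi+\int_Q\kappa(\rho,\theta)\nabla h(\theta)\cdot\nabla\psi-\int_\Omega\rho_0h(\theta_0)\psi(0)\\
&\qquad\geq\int_Q\Big(h'(\theta)\big(\bSS[\bu]:\nabla\bu-p\dv\bu\big)-h''(\theta)\kappa(\rho,\theta)|\nabla\theta|^2\Big)\psi.
\end{aligned}
\end{align}
\item For a.e.~$t\in(0,T)$, with $\eta_0$ denoting the entropy of the data,
\begin{align}\label{eq:w4}
E(t)\leq E_0,\qquad \int_\Omega\rho\eta(t)\geq\int_\Omega\rho_0\eta_0+\int_{Q_t}\Big(\frac{\bSS[\bu]:\nabla\bu}{\theta}+\kappa(\rho,\theta)|\nabla\log\theta|^2\Big).
\end{align}
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:1}
Assume \eqref{eq:mu1}--\eqref{eq:cases}. For every $T>0$ and all data satisfying \eqref{eq:data}, the problem \eqref{eq:mass}--\eqref{eq:temp} has a weak solution.
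\end{theorem}

\begin{remark}
A weak solution that is smooth on $\overline Q$, with $\rho,\theta>0$, is a classical solution. Indeed, letting $h$ tend to the identity in \eqref{eq:w3} shows that $\theta(0)\geq\theta_0$ and that the left-hand side of \eqref{eq:temp} exceeds the right-hand side by a function $e\geq0$. Adding the balance of kinetic energy gives $E(t)=E_0+\int_\Omega\rho_0(\theta(0)-\theta_0)+\int_{Q_t}e$. The energy inequality then forces $e=0$ and $\theta(0)=\theta_0$.
\end{remark}

\noindent\textbf{Proof of Theorem \ref{thm:1}.} The proof occupies Sections \ref{sec:41}--\ref{sec:45}. We use two families of cut-off functions. The first consists of $\varphi_l\in C_c^\infty((0,\infty))$ with $0\leq\varphi_l\leq1$, $\varphi_l=1$ on $[1/l,l]$ and $|\rho\varphi_l'(\rho)|\leq C$. The second is $\bbeta_j(\bv):=j\bbeta(\bv/j)$, where $\bbeta\in C_c^\infty(\mathbb{R}^3;\mathbb{R}^3)$ is the identity near the origin. Thus
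\[
|\bbeta_j(\bv)|\leq C|\bv|,\qquad |\bbeta_j'|\leq C,\qquad |\bbeta_j''|\leq C/j.
\]
We also use the following consequence of Egorov's theorem without further mention. If $f^n\rightharpoonup f$ in $L^2$, $g^n\to g$ a.e., and $f^ng^n$ is bounded in $L^2$, then $f^ng^n\rightharpoonup fg$ in $L^2$.

\subsection{Limit passage away from the vacuum}\label{sec:41}

\begin{lemma}\label{lem:1}
Let $(\rho^n,\bu^n,\theta^n)$ be approximate solutions with parameters $r_n$ and $N_n\to\infty$, which satisfy \eqref{eq:stop} on $[0,\tau]$. There exist a function $\rho\geq0$ on $Q_\tau$, and functions $\bu$ and $\theta>0$ on $P:=\{\rho>0\}$, such that along a subsequence:
\begin{itemize}
\item[(i)] $\rho^n\to\rho$ a.e.~and in $L^1(Q_\tau)$, $\sqrt{\mu(\rho^n)}\to\sqrt{\mu(\rho)}$ in $L^2(Q_\tau)$, and $\sigma(\rho^n)\rightharpoonup^*\sigma(\rho)$ in $L^\infty(0,\tau;W^{1,2}(\Omega))$;
\item[(ii)] $\theta^n\to\theta$ a.e.~on $P$, and $p^n/\sqrt{\mu(\rho^n)}\to\one_P\,p/\sqrt{\mu(\rho)}$ in $L^2(Q_\tau)$;
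\item[(iii)] $\bu^n\to\bu$ a.e.~on $P$, and $\rho^n\bu^n\to\rho\bu$ in $L^1(Q_\tau)$;
\item[(iv)] $\sqrt{\mu(\rho^n)}\nabla\bu^n\rightharpoonup\sqrt{\mu(\rho)}\nabla\bu$ in $L^2(P)$, where $\nabla\bu$ satisfies \eqref{eq:grad}.
\end{itemize}
\end{lemma}

\noindent\textit{Proof.} (i) Let $\zeta'\in C_c^\infty((0,\infty))$. We have $\partial_t\zeta(\rho^n)=-\zeta'(\rho^n)(\bu^n\cdot\nabla\rho^n+\rho^n\dv\bu^n)$. By \eqref{eq:B1} and \eqref{eq:B2}, $\zeta(\rho^n)$ is bounded in $W^{1,1}(Q_\tau)$, so a subsequence converges a.e. Using countably many monotone $\zeta$ that separate the points of $[0,\infty]$, we obtain a.e.~convergence of $\rho^n$. The other assertions follow from \eqref{eq:B1}.

(ii) Let $\zeta\in C_c^\infty((0,\infty))$ and $f'\in C_c^\infty((0,\infty))$. Omit the index $n$ and put $e:=\zeta(\rho)f'(\theta)/\rho$. Then
\[
\partial_t(\zeta(\rho)f(\theta))=f(\theta)\partial_t\zeta(\rho)-\zeta(\rho)\bu\cdot\nabla f(\theta)+\dv(e\kappa\nabla\theta)-\kappa\nabla\theta\cdot\nabla e+e(\Phi-p\dv\bu).
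\]
The field $e\kappa\nabla\theta$ is bounded in $L^2(Q_\tau)$, and the remaining terms are bounded in $L^1(Q_\tau)$. So $\zeta(\rho^n)f(\theta^n)$ is bounded in $L^2(0,\tau;W^{1,2}(\Omega))$, and its time derivative is bounded in $L^1(0,\tau;W^{-2,2}(\Omega))$. Such a sequence is relatively compact in $L^2(Q_\tau)$ \cite[Corollary 4]{Simon}. As in (i), $\theta^n$ converges a.e.~on $P$. The limit lies in $(0,\infty)$ by \eqref{eq:B1} and Fatou's lemma.

The functions $p^n/\sqrt{\mu(\rho^n)}\leq C\sqrt{\omega(\rho^n)}\,\theta^n$ are bounded in $L^{2q}(Q_\tau)$ and converge a.e.~on $P$. Outside $P$ they tend to zero in measure, because $\omega(\rho^n)\to0$ there and $\theta^n$ is bounded in $L^1(Q_\tau)$. Vitali's theorem completes the proof of (ii).

(iii) For each $l$, the sequence $\varphi_l(\rho^n)\rho^n\bu^n$ is bounded in $L^1(0,\tau;W^{1,1}(\Omega))$. By \eqref{eq:B1} and the Cauchy--Schwarz inequality, its distance from $\rho^n\bu^n$ in $L^1(Q_\tau)$ tends to zero as $l\to\infty$, uniformly in $n$. Hence the spatial Fej\'er means of $\rho^n\bu^n$ approximate $\rho^n\bu^n$ in $L^1(Q_\tau)$ uniformly in $n$. By \eqref{eq:G2}, \eqref{eq:B1}, \eqref{eq:B2} and \eqref{eq:B4}, each Fourier coefficient of $\rho^n\bu^n$ is bounded in $W^{1,1}(0,\tau)$ for large $n$. Thus $\rho^n\bu^n$ is relatively compact in $L^1(Q_\tau)$. Its limit vanishes outside $P$, again by the Cauchy--Schwarz inequality, and (iii) follows.

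(iv) Define $\nabla\bu$ on $P$ through the weak limit in (iv). With $\zeta:=\mu\varphi_l$, we may pass to the limit in
\[
\nabla\big(\zeta(\rho^n)\bbeta_j(\bu^n)\big)=\zeta(\rho^n)\bbeta_j'(\bu^n)\nabla\bu^n+\frac{\zeta'(\rho^n)}{\sigma'(\rho^n)}\bbeta_j(\bu^n)\otimes\nabla\sigma(\rho^n).
\]
We have $|\zeta'|/\sigma'\leq C\sqrt\rho$ and $\mu|\bu|\leq\sigma\sqrt\rho\,|\bu|$. Dominated convergence as $j,l\to\infty$ therefore gives \eqref{eq:grad}. \hfill$\Box$

\medskip
Lemma \ref{lem:1} does not exclude concentration of $\rho^n|\bu^n|^2$. We therefore renormalize the velocity, an idea due to Lacroix-Violet and Vasseur \cite{LV}. For a triple with initial values $\rho(0)$ and $\bu(0)$, put
\[
\mathcal R_j(\bpsi):=\int_{Q}\rho\bbeta_j(\bu)\cdot\Dt\bpsi-\int_{Q}\big(\bbeta_j'(\bu)(\bSS[\bu]-p\bII)\big):\nabla\bpsi+\int_\Omega\rho(0)\bbeta_j(\bu(0))\cdot\bpsi(0).
\]
In the situation of Lemma \ref{lem:1} with $\tau=T$, the first two integrals converge to those of the limit triple. Indeed, $\rho^n\bbeta_j(\bu^n)$ and $\bbeta_j(\bu^n)\otimes\rho^n\bu^n$ converge in $L^1(Q)$. Moreover, $\sqrt{\mu(\rho^n)}\bbeta_j'(\bu^n)$ converges in $L^2(Q)$ to a function that vanishes outside $P$, so (ii) and (iv) apply.

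\subsection{Limit passage in the Galerkin approximation}\label{sec:42}

As $\bu(t)$ need not belong to $X_N$, the approximate solutions have no energy balance. The next lemma recovers it as $N\to\infty$, and thereby excludes the second alternative in \eqref{eq:alt}.

\begin{lemma}\label{lem:2}
Fix $r$. There is a sequence $N\to\infty$ along which $\tau_N=T$ and, for all $j$ and all $\bpsi\in C_c^1([0,T)\times\Omega;\mathbb{R}^3)$,
\begin{align}\label{eq:lem2}
\lim_{N\to\infty}\int_0^T[E^N(t)-E_0^r]_+\dd t=0,\qquad \limsup_{N\to\infty}|\mathcal R^N_j(\bpsi)|\leq C\Big(\frac1j+r^\gamma\Big)\|\bpsi\|_{C^1}.
\end{align}
The constant $C$ is independent of $r$, $j$ and $\bpsi$.
\end{lemma}

\noindent\textit{Proof.} Let $\tau>0$ be such that $\tau_N\geq\tau$ along a sequence, and apply Lemma \ref{lem:1} to that sequence.

\smallskip\noindent\textit{(a) The limit equations.} By \eqref{eq:B3}, the proof of Lemma \ref{lem:1}(iii) also applies to $\rho^N\bz^N=\nabla\mu(\rho^N)$, whose Fourier coefficients converge in $L^1(0,\tau)$. Thus $\by^N:=(\bu^N,\bz^N)$ converges to $\by=(\bu,\bz)$ a.e.~on $P$. We define the symmetric matrix $\nabla\bz$ on $P$ as in Lemma \ref{lem:1}(iv), and set $\bz$ and $\nabla\bz$ equal to zero elsewhere.

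We have $\rho^N|\by^N|^2\leq C\sqrt{\mu^N}\cdot\sqrt{\omega^N}|\by^N|^2$. The first factor converges in $L^2$ and the second is bounded in $L^2$. Likewise $\omega^N|\bu^N|^3$ is the product of $(\omega^N)^{1/4}$, which converges in $L^4$ by \eqref{eq:B3}, and a function bounded in $L^{4/3}$. Both expressions are therefore equi-integrable and tend to zero in $L^1(Q_\tau\setminus P)$. Hence the convective terms and the drag converge in $L^1(Q_\tau)$. From \eqref{eq:G2} and \eqref{eq:z} we obtain
\begin{align}\label{eq:y}
\partial_t(\rho\by)+\dv(\rho\by\otimes\bU)=\dv(\sqrt\mu\,\bFF)+\bg,
\end{align}
where $\bU:=\bu$, $\bg:=(-r\omega|\bu|^2\bu,\boldsymbol0)$, and $\bFF\in L^2(Q_\tau)$ vanishes outside $P$ and is given by
\[
\sqrt\mu\,\bFF:=\big(\bSS[\bu]+r\bSS[\bz]-p\bII,\ \mu\bAA(\bu)-\tfrac12\bSS[\bu]\big).
\]
To incorporate the initial conditions, we extend $\rho$ and $\by$ to $t<0$ by their smooth initial values, and $\bU$, $\bFF$, $\bg$ by zero. Then \eqref{eq:y} holds in distributions on $Q':=(-1,\tau)\times\Omega$.

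By \eqref{eq:B3}, $\omega(1+|\by|^4)\in L^1(Q')$. For $\zeta\in C_c^\infty((0,\infty))$, weak limits in the corresponding identities for the smooth solutions give
\begin{align}\label{eq:loc}
\begin{gathered}
\nabla\zeta(\rho)=\zeta'(\rho)\omega\bz\in L^4,\qquad \partial_t\zeta(\rho)=-\bU\cdot\nabla\zeta(\rho)-\rho\zeta'(\rho)\dv\bU\in L^2,\\
\zeta(\rho)\by\in L^4,\qquad \nabla(\zeta(\rho)\by)=\zeta(\rho)\nabla\by+\by\otimes\nabla\zeta(\rho)\in L^2.
\end{gathered}
\end{align}
Furthermore $\sqrt{\mu(\rho)}\in W^{1,2}(Q')$, because the smooth solutions satisfy
\[
|\nabla_{t,x}\sqrt\mu|\leq C\sqrt\omega\,(1+|\by|^2)+C\sqrt\mu\,|\nabla\bu|.
\]

\smallskip\noindent\textit{(b) A chain rule.} Let $\beta\in C^2(\mathbb{R}^6)$ have bounded second derivatives, and let $\psi\in C_c^1(Q')$. Assume that $\beta$ is bounded or that $\psi$ depends only on $t$. We claim that
\begin{align}\label{eq:chain}
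\int_{Q'}\rho\beta(\by)(\partial_t\psi+\bU\cdot\nabla\psi)=\int_{Q'}\sqrt\mu\,\bFF:\big(\psi\beta''(\by)\nabla\by+\beta'(\by)\otimes\nabla\psi\big)-\int_{Q'}\psi\,\bg\cdot\beta'(\by).
\end{align}

We first check that \eqref{eq:y} may be multiplied by $\xi(\rho)$, where $\xi\in C_c^\infty((0,\infty))$. The equation has the form $\dv_{t,x}(\sqrt\mu\,V)=\bg$ with $V\in L^2(Q')$ and $\bg\in L^1(Q')$. Write $\xi(\rho)=f(\mu(\rho))$, and let a subscript $\varepsilon$ denote mollification in $(t,x)$. Multiply the mollified equation by $f(\mu_\varepsilon)$. By the Cauchy--Schwarz inequality,
\[
|(\sqrt\mu\,V)_\varepsilon|\,|\nabla_{t,x}f(\mu_\varepsilon)|\leq2\mu_\varepsilon|f'(\mu_\varepsilon)|\,\big((|V|^2)_\varepsilon\big)^{1/2}\big((|\nabla_{t,x}\sqrt\mu|^2)_\varepsilon\big)^{1/2}.
\]
The factor $\mu_\varepsilon|f'(\mu_\varepsilon)|$ is bounded, so the right-hand side is locally equi-integrable. Vitali's theorem now justifies the product rule as $\varepsilon\to0$.

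Fix $l$ and take $\zeta\in C_c^\infty((0,\infty))$ equal to $1$ near the support of $\varphi_l$. Put $\xi(\rho):=\zeta(\rho)/\rho$ and $\bv:=\zeta(\rho)\by$. The product rule and \eqref{eq:loc} give
\[
\partial_t\bv=\dv(\xi\sqrt\mu\,\bFF)+\big[-\bU\cdot\nabla\bv-\sqrt\mu\,\bFF\nabla\xi(\rho)+\xi\bg-\rho\zeta'(\rho)\by\dv\bU\big].
\]
Here $\bv\in L^4$, $\nabla\bv\in L^2$, $\xi\sqrt\mu\,\bFF\in L^2$, and the bracket belongs to $L^{4/3}$. The function $\Xi:=\rho\varphi_l(\rho)\psi$ is bounded, with $\nabla\Xi\in L^4$ and $\partial_t\Xi\in L^2$. We may therefore test the mollified equation with $\Xi\beta'(\bv_\varepsilon)$ and let $\varepsilon\to0$. Since $\bv=\by$ wherever $\rho\in\operatorname{supp}\varphi_l$, the result is
\[
\int_{Q'}\beta(\by)\big(\partial_t\Xi+\dv(\Xi\bU)\big)=\int_{Q'}\sqrt\mu\,\bFF:\nabla\big(\varphi_l(\rho)\psi\beta'(\by)\big)-\int_{Q'}\varphi_l(\rho)\psi\,\bg\cdot\beta'(\by).
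\]
By \eqref{eq:loc}, $\partial_t\Xi+\dv(\Xi\bU)=\rho\varphi_l(\partial_t\psi+\bU\cdot\nabla\psi)-\rho^2\varphi_l'\psi\dv\bU$. By \eqref{eq:el1}, the two integrands that contain $\varphi_l'$ are bounded by
\[
C|\rho\varphi_l'(\rho)|\,\sqrt\omega\,(1+|\by|^2)\big(\sqrt\mu\,|\dv\bU|+|\bFF|\big).
\]
Their integrals tend to zero as $l\to\infty$, by dominated convergence. The other terms converge by the same theorem, and \eqref{eq:chain} follows.

\smallskip\noindent\textit{(c) The energy.} Take $\beta(\by)=\frac12|\bu|^2+r|\bz|^2$ and $\psi=\psi(t)$ in \eqref{eq:chain}. The terms $r\bSS[\bz]:\nabla\bu$ and $-r\bSS[\bu]:\nabla\bz$ cancel, $\bAA(\bu):\nabla\bz=0$, and the drag is dissipative. Hence, for a.e.~$t<\tau$,
\begin{align}\label{eq:kin}
\int_\Omega\tfrac12\rho|\bu|^2(t)+\int_{Q_t}\big(\bSS[\bu]:\nabla\bu-p\dv\bu\big)\leq E_0^r-\Theta(0).
\end{align}
The factor $\rho^N/(\rho^N+r)$ tends to zero outside $P$. So $\bHH^N\rightharpoonup\bHH$ in $L^2(Q_\tau)$, where $|\bHH|^2\leq\bSS[\bu]:\nabla\bu$, and $J_r\bHH^N\to J_r\bHH$ pointwise and boundedly. Passing to the limit in \eqref{eq:Theta} by Lemma \ref{lem:1}(ii) and (iv), we get, for a.e.~$t<\tau$,
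\[
\int_\Omega\rho\theta(t)=\lim_{N\to\infty}\Theta^N(t)\leq\Theta(0)+\int_{Q_t}\big(\bSS[\bu]:\nabla\bu-p\dv\bu\big).
\]
Together with \eqref{eq:kin}, this shows that
\begin{align}\label{eq:Er}
\lim_{N\to\infty}\Theta^N(t)\leq E(t)\leq E_0^r\leq L-1\qquad\mbox{for a.e.~$t<\tau$}.
\end{align}

\smallskip\noindent\textit{(d) Conclusion.} Suppose that $\Theta^N(\tau_N)=L$ along a sequence, and that $\tau_N\to\tau_*$. The equicontinuity from Step 7 and the bound $\Theta^N(0)\leq L-1$ give $\tau_*>0$. They also give a time $\tau<\tau_*$ and an interval of positive length in $(0,\tau)$ on which $\Theta^N\geq L-\frac12$ for all large $N$. This contradicts \eqref{eq:Er}. Thus $\tau_N=T$ for large $N$, and we may take $\tau=T$.

By (a) and Lemma \ref{lem:1}, $E^N\to E$ in $L^1(0,T)$. So \eqref{eq:Er} proves the first assertion in \eqref{eq:lem2}. For the second, recall that $\mathcal R_j^N(\bpsi)\to\mathcal R_j(\bpsi)$, and apply \eqref{eq:chain} to the components of $\bbeta_j(\bu)$. The term containing $\bbeta_j''$ is at most $C\|\bpsi\|_{C^1}/j$, because $\bFF$ and $\sqrt\mu\,\nabla\bu$ are bounded in $L^2(Q)$ independently of $r$. The remaining artificial terms are at most $Cr^\gamma\|\bpsi\|_{C^1}$ by \eqref{eq:B4}. \hfill$\Box$

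\subsection{Limit passage in the balances of mass, momentum and energy}\label{sec:43}

Let $r_n\to0$, and let $(\bpsi_i)_{i\geq1}$ be dense in $C_c^1([0,T)\times\Omega;\mathbb{R}^3)$ for the $C^1$ norm. By Lemma \ref{lem:2} we can choose $N_n\geq n$ such that the corresponding \textit{smooth} approximate solution $(\rho^n,\bu^n,\theta^n)$ satisfies \eqref{eq:stop} on $[0,T]$ and
\[
\int_0^T[E^n-E_0^{r_n}]_+\leq\frac1n,\qquad |\mathcal R_j^n(\bpsi_i)|\leq C\Big(\frac1j+r_n^\gamma\Big)\|\bpsi_i\|_{C^1}+\frac1n\quad\mbox{for $i,j\leq n$}.
\]
From now on $(\rho,\bu,\theta)$ is the limit of this sequence given by Lemma \ref{lem:1}. So far $\theta$ is defined only on $P$. Fatou's lemma and weak lower semicontinuity give $E(t)\leq E_0$ for a.e.~$t$, the bounds \eqref{eq:B1}, and
\begin{align}\label{eq:limb}
\mu|\nabla\bu|^2+\omega\theta^2+\omega\theta+p|\dv\bu|\in L^1(Q).
\end{align}

The smooth solutions satisfy \eqref{eq:w1} with their own initial values, and Lemma \ref{lem:1} allows us to pass to the limit. Next, $\mathcal R_j^n(\bpsi_i)\to\mathcal R_j(\bpsi_i)$, where the limit is formed with the data $\rho_0$, $\bu_0$. By density, $|\mathcal R_j(\bpsi)|\leq C\|\bpsi\|_{C^1}/j$ for every test function $\bpsi$. As $j\to\infty$, dominated convergence gives \eqref{eq:w2}.

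\subsection{Limit passage in the renormalized temperature equation}\label{sec:44}

Outside $P$ the sequence $\theta^n$ may oscillate in time. As in \cite{F}, we define the temperature there through weak limits of a primitive of the conductivity. We then have to show that the function so obtained satisfies \eqref{eq:w3} for every $h$.

Let $T_k(s):=\min\{s,k\}$ and $K(s):=\int_0^s\kappa(0,s')\dd s'$. We let $k\geq1$ run through an increasing unbounded sequence for which the sets $P\cap\{\theta=k\}$ are null. By \eqref{eq:kappa} and \eqref{eq:B2},
\[
\int_Q(1+m(\rho^n))|\nabla K(T_k(\theta^n))|^2\leq C(k).
\]
After extracting a diagonal subsequence, we may define $\theta_k:Q\to[0,k]$ by
\begin{align}\label{eq:thk}
K(T_k(\theta^n))\rightharpoonup K(\theta_k)\quad\mbox{in $L^2(0,T;W^{1,2}(\Omega))$}.
\end{align}
The functions $\theta_k$ are nondecreasing in $k$, and $\theta_k=T_k(\theta)$ on $P$. Since $K^{-1}$ is $C^1$ and Lipschitz, $\theta_k\in L^2(0,T;W^{1,2}(\Omega))$. Put $\kappa_k:=\kappa(\rho,\theta_k)$. Lower semicontinuity gives $\kappa_k|\nabla\theta_k|^2\in L^1(Q)$. We also set
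\[
g_k:=\one_{P\cap\{\theta<k\}}\big(\bSS[\bu]:\nabla\bu-p\dv\bu\big)\in L^1(Q).
\]

\begin{lemma}\label{lem:3}
For every concave nondecreasing $h\in C^2([0,\infty))$ and every nonnegative $\psi\in C_c^1([0,T)\times\Omega)$,
\begin{align}\label{eq:hk}
\begin{aligned}
&-\int_Q\rho h(\theta_k)\Dt\psi+\int_Q\kappa_k\nabla h(\theta_k)\cdot\nabla\psi-\int_\Omega\rho_0h(T_k(\theta_0))\psi(0)\\
&\qquad\geq\int_Q\big(h'(\theta_k)g_k-h''(\theta_k)\kappa_k|\nabla\theta_k|^2\big)\psi.
\end{aligned}
\end{align}
\end{lemma}

\noindent\textit{Proof.} \textit{(a) Removal of large densities.} For $\varepsilon\in(0,1)$ choose a smooth compactly supported $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1/\varepsilon]$ and $|\rho\chi'(\rho)|\leq\varepsilon$. Let $\Psi\in C_c^1([0,T)\times\Omega)$ be nonnegative. Multiply \eqref{eq:G3} by $\chi(\rho^n)\Psi$ times the derivative of a smooth concave approximation of $T_k$, and discard the term with the second derivative, which has a sign. We remove the smoothing and omit the index $n$, to get
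\begin{align}\label{eq:Tk}
\begin{aligned}
&-\int_Q\rho\chi T_k(\theta)\Dt\Psi+\int_Q\chi\kappa\nabla T_k(\theta)\cdot\nabla\Psi-\int_\Omega(\rho\chi T_k(\theta)\Psi)(0)\\
&\qquad\geq\int_Q\chi\one_{\{\theta<k\}}(\Phi-p\dv\bu)\Psi-\int_Q\big(\rho^2\chi'T_k(\theta)\dv\bu+\kappa\chi'\nabla T_k(\theta)\cdot\nabla\rho\big)\Psi.
\end{aligned}
\end{align}
On $\{\rho\geq1,\ \theta<k\}$ we have $\kappa\leq C(k)\mu$, in both cases of \eqref{eq:cases}. So the last bracket is bounded in absolute value by
\[
\varepsilon\rho\theta|\dv\bu|+\varepsilon C(k)\sqrt\kappa\,|\nabla\log\theta|\,\sqrt{\theta/\omega}\,|\nabla\rho|.
\]
By \eqref{eq:B2}, its integral is at most $\varepsilon C(k)$.

We now let $n\to\infty$. The flux in \eqref{eq:Tk} equals
\[
\chi(\rho^n)\frac{\kappa(\rho^n,T_k(\theta^n))}{\kappa(0,T_k(\theta^n))}\,\nabla K(T_k(\theta^n)).
\]
The coefficient is bounded, and it converges to $\chi(\rho)\kappa_k/\kappa(0,\theta_k)$ a.e.~on $P$. It does so outside $P$ as well, because $\kappa(\rho,s)/\kappa(0,s)\to1$ as $\rho\to0$, uniformly for $s\in[0,k]$. By \eqref{eq:thk}, the flux converges weakly in $L^2(Q)$ to $\chi(\rho)\kappa_k\nabla\theta_k$.

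Every weak limit of $J_{r_n}\bHH^n$ in $L^2(Q)$ coincides with $\bGG$ on $P$. We restrict the nonnegative term containing $\Phi^n$ to $P$ and use lower semicontinuity. The term containing $p^n\dv\bu^n$ converges by Lemma \ref{lem:1}(ii) and (iv). Writing $f:=\theta_k$, $f_0:=T_k(\theta_0)$, $\varrho:=\rho\chi(\rho)$ and $\varrho_0:=\rho_0\chi(\rho_0)$, we obtain
\begin{align}\label{eq:f}
-\int_Q\varrho f\Dt\Psi+\int_Q\chi\kappa_k\nabla f\cdot\nabla\Psi\geq\int_\Omega\varrho_0f_0\Psi(0)+\int_Q\chi g_k\Psi-\varepsilon C(k)\|\Psi\|_{L^\infty(Q)}.
\end{align}
The function $\varrho$ is bounded, and $\varrho\bu$ and $\chi\kappa_k\nabla f$ belong to $L^2(Q)$. By approximation, \eqref{eq:f} holds for all nonnegative $\Psi\in W^{1,2}(Q)\cap L^\infty(Q)$ that vanish near $t=T$. For the present $\chi$, the identity \eqref{eq:w1} holds for such test functions too, without the sign condition.

\smallskip\noindent\textit{(b) Renormalization.} By \eqref{eq:w1} with $\chi=1$ we may assume that $h(0)=0$. We use the exponential time average of Landes \cite{Landes}, taken over the future:
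\[
f_\nu(t):=\frac1\nu\int_t^T\mathrm{e}^{(t-s)/\nu}f(s)\dd s,\qquad \nu\,\partial_tf_\nu=f_\nu-f.
\]
Then $0\leq f_\nu\leq k$ and $f_\nu\in W^{1,2}(Q)$, and $f_\nu\to f$ in $L^2(0,T;W^{1,2}(\Omega))$ as $\nu\to0$. Put $\Gamma(s):=sh'(s)-h(s)$. Take $\Psi=h'(f_\nu)\psi$ in \eqref{eq:f}, and add \eqref{eq:w1} tested with $\Gamma(f_\nu)\psi$. The terms with material derivatives combine into
\[
-\int_Q\varrho\big(h(f_\nu)+h'(f_\nu)(f-f_\nu)\big)\Dt\psi+\frac1\nu\int_Q\varrho h''(f_\nu)(f-f_\nu)^2\psi-\int_Qh''(f_\nu)(f-f_\nu)\,\varrho\bu\cdot\nabla f_\nu\,\psi.
\]
The second term is nonpositive and stands on the larger side of the inequality, so it may be dropped. The third tends to zero, since $\varrho\bu\cdot\nabla f_\nu$ converges in $L^1(Q)$, while $f-f_\nu$ is bounded and tends to zero in measure. By concavity, the initial terms on the smaller side satisfy
\[
\int_\Omega\varrho_0\big(h(f_\nu(0))+h'(f_\nu(0))(f_0-f_\nu(0))\big)\psi(0)\geq\int_\Omega\varrho_0h(f_0)\psi(0).
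\]
Finally, $|\Gamma(f)|\leq Cf$. Hence the limit of $\int_Q\rho^2\chi'(\dv\bu)\Gamma(f_\nu)\psi$ is at most $C\varepsilon$ in absolute value, by \eqref{eq:limb}. Letting $\nu\to0$, we find that
\[
-\int_Q\varrho h(f)\Dt\psi+\int_Q\chi\kappa_k\nabla f\cdot\nabla(h'(f)\psi)\geq\int_\Omega\varrho_0h(f_0)\psi(0)+\int_Q\chi g_kh'(f)\psi-\varepsilon C(k,h,\psi).
\]
Dominated convergence as $\varepsilon\to0$ gives \eqref{eq:hk}. \hfill$\Box$

\subsection{Limit passage in the truncation level and the entropy inequality}\label{sec:45}

Take $h(s)=\log(\varepsilon+s)$, with $\varepsilon\in(0,1)$, and $\psi=\psi(t)$ in \eqref{eq:hk}. For a.e.~$t$,
\begin{align}\label{eq:log}
\int_{Q_t}\Big(\frac{g_k}{\varepsilon+\theta_k}+\kappa_k|\nabla\log(\varepsilon+\theta_k)|^2\Big)\leq\int_\Omega\rho\log(\varepsilon+\theta_k)(t)-\int_\Omega\rho_0\log(\varepsilon+T_k(\theta_0)).
\end{align}
The right-hand side is bounded independently of $\varepsilon$ and $k$. By \eqref{eq:el1}, $p|\dv\bu|\leq\frac12\bSS[\bu]:\nabla\bu+C\omega\theta^2$. Since $\omega\theta\in L^1(Q)$, it follows that
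\begin{align}\label{eq:log2}
\int_{P\cap\{\theta<k\}}\frac{\bSS[\bu]:\nabla\bu}{\varepsilon+\theta}+\int_Q\kappa_k|\nabla\log(\varepsilon+\theta_k)|^2\leq C.
\end{align}
The limit triple conserves mass and satisfies \eqref{eq:B1}. Hence the sets $\Omega_t$ of Step 2 can be formed for it, and \eqref{eq:poin} holds for a.e.~$t$. Consequently $\log(\varepsilon+\theta_k)$ is bounded in $L^2(0,T;W^{1,2}(\Omega))$.

Let $\varepsilon\to0$ and then $k\to\infty$. The monotone limit
\[
\theta:=\lim_{k\to\infty}\theta_k
\]
is positive and finite a.e.~in $Q$, and on $P$ it agrees with the function $\theta$ found earlier. Moreover,
\begin{align}\label{eq:final}
\log\theta_k\rightharpoonup\log\theta\ \mbox{ in $L^2(0,T;W^{1,2}(\Omega))$},\qquad \sqrt{\kappa_k}\,\nabla\log\theta_k\rightharpoonup\sqrt{\kappa(\rho,\theta)}\,\nabla\log\theta\ \mbox{ in $L^2(Q)$}.
\end{align}
This establishes the remaining regularity required in Definition \ref{def:1}.

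Now let $h$ be as in \eqref{eq:w3}. For large $k$, the terms of \eqref{eq:hk} that do not contain $\kappa_k$ already equal their counterparts in \eqref{eq:w3}. The flux is the product of $\sqrt{\kappa_k}\,\nabla\log\theta_k$ and $\sqrt{\kappa_k}\,\theta_kh'(\theta_k)$. The second factor converges in $L^2(Q)$, being dominated by $C\sqrt{1+m(\rho)}$. The coefficient $-h''(\theta_k)\theta_k^2$ is nonnegative and bounded, and it converges a.e. So \eqref{eq:final} and lower semicontinuity give \eqref{eq:w3}.

By \eqref{eq:log2}, $\bSS[\bu]:\nabla\bu/\theta\in L^1(Q)$. Hence the function
\[
\rho|\dv\bu|\leq C\big(\bSS[\bu]:\nabla\bu/\theta+\omega\theta\big)
\]
is integrable as well. Letting $\varepsilon\to0$ and $k\to\infty$ in \eqref{eq:log}, we get, for a.e.~$t$,
\[
\int_{Q_t}\Big(\frac{\bSS[\bu]:\nabla\bu}{\theta}-R\rho\dv\bu+\kappa(\rho,\theta)|\nabla\log\theta|^2\Big)\leq\int_\Omega\rho\log\theta(t)-\int_\Omega\rho_0\log\theta_0.
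\]
On the other hand, take $\chi(\rho)=\int_1^\rho\varphi_l(s)s^{-1}\dd s$ in \eqref{eq:w1} and let $l\to\infty$. This gives
\[
\int_\Omega\rho\log\rho(t)-\int_\Omega\rho_0\log\rho_0=-\int_{Q_t}\rho\dv\bu.
\]
The last two relations combine to give the entropy inequality in \eqref{eq:w4}. Theorem \ref{thm:1} is proved. \hfill$\Box$

\section{Conclusions}\label{sec:5}

We have constructed global large-data weak solutions for a three-dimensional heat-conducting perfect gas with nonlinear Bresch--Desjardins viscosities. No cold pressure, radiation, capillarity or drag remains in the equations, and the conductivity may grow sublinearly with the temperature. The heat balance holds as a renormalized variational inequality, and the energy inequality makes this formulation equivalent to the classical one for smooth solutions.

The proof needs a conductivity that stays positive in vacuum and grows with the density as in \eqref{eq:kappa}--\eqref{eq:cases}. It does not cover the endpoint $a=a_*$, constant transport coefficients or domains with boundary. We also do not know whether the solutions conserve their total energy.

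\end{document}
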